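\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}

\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\cF{{\mathcal F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}

\title{A Lefschetz property for the torsion homology of arithmetic hyperbolic manifolds}
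\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F75 (primary); 11E57, 20H05, 22E40 (secondary)}

\begin{abstract}
We prove the virtual Lefschetz property in degree one, with finite coefficients, for arithmetic hyperbolic manifolds of simplest type. Apart from finitely many metaplectic classes, every class that survives in the congruence tower is detected on a totally geodesic surface, and one commensurability class of surfaces suffices. We deduce this from a non-abelian statement: the congruence kernels of the corresponding Fuchsian groups normally generate the congruence kernel of the ambient spin group, up to its finite central quotient. The results apply in particular to closed manifolds of dimension three.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

An arithmetic locally symmetric space that contains one totally geodesic submanifold of finite volume contains infinitely many, since one can translate by the commensurator. The \emph{virtual Lefschetz property} is the principle that these translates, taken together, detect cohomology of low degree as a hyperplane section does. With complex coefficients it is known in many cases, by Hodge theory or by the spectral theory of automorphic forms.

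Neither method sees torsion. For congruence hyperbolic $3$-manifolds this is a serious restriction: the first Betti number is often zero, while the order of the torsion in the first homology is expected to be exponential in the volume \cite{bv}. It is therefore natural to ask whether the Lefschetz property holds with finite coefficients.

We answer this question in degree one for the hyperbolic manifolds attached to quadratic forms. We begin with a simplified statement; the definitions and the full results occupy the rest of the introduction.

\begin{mthm} \label{mthm:main}
Let $X$ be a congruence hyperbolic manifold of simplest type and of dimension $n \ge 3$, compact or not. Let $Y \rightarrow X$ be the totally geodesic surface attached to an indefinite ternary subspace of the underlying quadratic space, and let $p \ge 5$ be prime. Suppose that $\alpha \in H^1(X,\mathbf{F}_p)$ has nonzero pullback to every congruence cover of $X$. Then there is a totally geodesic surface $Y' \rightarrow X$, commensurable with $Y$, such that $\alpha$ has nonzero pullback to every congruence cover of $Y'$.
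\end{mthm}

\subsection{Motivation}

The first motivation is the study of torsion automorphic forms. The surfaces $Y'$ are Shimura curves or modular curves, whose mod $p$ cohomology comes from classical modular forms. Main Theorem \ref{mthm:main} says that a mod $p$ class on $X$ has a nonzero period along a cycle on such a curve, even when the class does not lift to characteristic zero.

The second is the congruence subgroup problem. The lattices considered here have infinite congruence kernel, and one would like to know where their non-congruence subgroups come from. We show that, up to a cyclic group of order at most $6$, all failure of the congruence subgroup property is visible on Fuchsian subgroups.

\subsection{Relation to previous work}

Oda \cite{oda} proved the first Lefschetz property, for the complex cohomology of ball quotients in degree one. Harris--Li \cite{hl} and Venkataramana \cite{venky} treated higher degrees. For real hyperbolic manifolds, the property in characteristic zero is due to Bergeron \cite{bergeron} and Bergeron--Clozel \cite{bc}, who use the restriction principle of Burger--Sarnak \cite{bs}.

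The idea of studying restriction in degree one through congruence kernels is due to Raghunathan and Venkataramana \cite{rv}. They applied it to certain pairs of larger groups in order to produce nonzero first Betti numbers. For groups that are isotropic over the ground field, Prasad and Rapinchuk \cite{pr16} used unipotent elements to show that one element normally generates the congruence kernel up to finite index. In the noncompact case our results are close to theirs.

The new content is thus in the compact case, and its core is dimension three. There are no unipotent elements, and Kneser's method \cite{kneser} for spin groups does not apply, because the stabilizer of two vectors is a torus and fails strong approximation. We know of no earlier result for these manifolds with finite coefficients.

Three existing ideas enter the proof. From Kneser we take the idea of correcting an element by the stabilizer of a vector. From \cite{pr16} and the earlier work of Rapinchuk surveyed in \cite{pr10} we take the use of centralizers of rational elements to prove centrality. In dimension at least four we use commuting lifts of local groups, as in the centrality criterion of \cite{pr16}.

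\subsection{Spin groups and geodesic surfaces} \label{subsec:setup}

Let $F$ be a totally real field with finite adeles $\A_f$, and fix a real place $\sigma$. Let $(V,Q)$ be a quadratic space over $F$ of dimension $n+1 \ge 4$, of signature $(n,1)$ at $\sigma$ and positive definite at the other real places. We write $\langle \cdot,\cdot \rangle$ for the bilinear form with $\langle x,x \rangle = Q(x)$, and set $G = \Spin(V)$. A subgroup of $G(F)$ is \emph{congruence} if it equals $G(F) \cap K$ for a compact open $K \subseteq G(\A_f)$, and \emph{arithmetic} if it is commensurable with a congruence subgroup. The manifolds of Main Theorem \ref{mthm:main} are the quotients $\Gamma \backslash \mathbf{H}^n$ by torsion-free congruence subgroups.

A ternary subspace $W \subseteq V$ of signature $(2,1)$ at $\sigma$ gives a subgroup $H_W = \Spin(W)$ of $G$. Setting $\Gamma_W = \Gamma \cap H_W(F)$, we obtain a totally geodesic immersion $\Gamma_W \backslash \mathbf{H}^2 \rightarrow \Gamma \backslash \mathbf{H}^n$. The even Clifford algebra $\Cl^0(W)$ is a quaternion algebra over $F$, split at $\sigma$ and ramified at the other real places, and $H_W$ is its group of elements of norm one.

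We fix, once and for all, a quaternion algebra $B$ that arises in this way, and define
\[\cF = \{W \subseteq V \textrm{ nondegenerate of dimension } 3 : \Cl^0(W) \cong B\}.\]
This set is stable under $G(F)$. Its members have signature $(2,1)$ at $\sigma$ and give commensurable surfaces.

Let $E = F$ if $n \ge 4$, and let $E = F(\sqrt{\det V})$ if $n=3$. We write $m$ for the number of roots of unity in $E$. Thus $m=2$ unless $n=3$, $F=\Q$, and $E$ is $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$.

\subsection{Congruence kernels}

Let $\wh{G}$ be the completion of $G(F)$ for the topology defined by the arithmetic subgroups. By strong approximation there is an exact sequence
\[1 \rightarrow C(G) \rightarrow \wh{G} \rightarrow G(\A_f) \rightarrow 1,\]
whose kernel is the profinite \emph{congruence kernel}. The same holds for each $H_W$, and the inclusion $H_W \subseteq G$ induces a continuous homomorphism $j_W: \wh{H}_W \rightarrow \wh{G}$ with $j_W(C(H_W)) \subseteq C(G)$. We set
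\[\mu_G = C(G)/\ol{[C(G),\wh{G}]}.\]
This group is dual to the metaplectic kernel, and is cyclic of order dividing $m$. (See Theorem \ref{thm:pr}.)

\subsection{Main theorems}

All of our results follow from the next one.

\begin{mthm}[Generation] \label{mthm:generation}
The closed normal subgroup of $\wh{G}$ generated by the groups $j_W(C(H_W))$ for $W \in \cF$ is equal to $\ol{[C(G),\wh{G}]}$. In particular, its index in $C(G)$ divides $m$.
\end{mthm}

The smallest congruence subgroup containing an arithmetic subgroup $\Gamma$ is called its congruence closure.

\begin{corollary}[Congruence criterion] \label{coro:criterion}
Let $\Gamma \subseteq G(F)$ be arithmetic, and suppose that $\Gamma_W$ is a congruence subgroup of $H_W(F)$ for every $W \in \cF$. Then $\Gamma$ is normal in its congruence closure, with cyclic quotient of order dividing $m$.
\end{corollary}

For a finite abelian group $A$, let $\wt{H}^1(G,A) = \varinjlim H^1(\Gamma,A)$, where $\Gamma$ runs over the congruence subgroups. Define $\wt{H}^1(H_W,A)$ in the same way. The following result contains Main Theorem \ref{mthm:main}.

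\begin{mthm}[Lefschetz property, finite coefficients] \label{mthm:lefschetz}
For every finite abelian group $A$, restriction gives an exact sequence
\[0 \rightarrow \Hom(\mu_G,A) \rightarrow \wt{H}^1(G,A) \rightarrow \prod_{W \in \cF} \wt{H}^1(H_W,A).\]
\end{mthm}

There is also a statement at each fixed level. If $\Gamma = G(F) \cap K$, then $H_1(\Gamma,\Z)$ surjects onto the finite group $K/\ol{[K,K]}$, which is computed locally. Adapting the terminology of Calegari and Venkatesh \cite{cv}, we call the kernel the \emph{essential homology} $H_1^{\mathrm{ess}}(\Gamma)$. We use the same definition for $\Gamma_W$.

\begin{mthm}[Lefschetz property, integral form] \label{mthm:integral}
For every congruence subgroup $\Gamma \subseteq G(F)$, the cokernel of
\[\bigoplus_{W \in \cF} H_1^{\mathrm{ess}}(\Gamma_W) \rightarrow H_1^{\mathrm{ess}}(\Gamma)\]
is cyclic of order dividing $m$.
\end{mthm}

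\begin{remark}
The group $\mu_G$ can be nontrivial. For $\SL_2$ over $\Q(\sqrt{-3})$, for example, Kubota's cubic character \cite{kubota} gives a quotient of order $3$. We prove nothing about cohomology of degree greater than one, or about arithmetic hyperbolic manifolds that do not come from quadratic forms.
\end{remark}

\subsection{Overview of proof}

Let $\wt{G}$ be the quotient of $\wh{G}$ by the normal subgroup in Main Theorem \ref{mthm:generation}, and let $D$ be the image of $C(G)$ in $\wt{G}$. The task is to show that $D$ is central. By construction, each group $H_W(\A_f)$ lifts to $\wt{G}$.

\subsubsection{Dimension three}
Here $G(F)$ is the norm one group of $B \otimes_F E$. Subject to finitely many local conditions, an element $h$ whose trace lies in $F$ belongs to some $H_W(F)$. It therefore commutes in $\wt{G}$ with a lift of an entire local torus, which may be noncompact.

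These elements lie on a hypersurface in $G$, but we show that they approximate every element of $D$. Inside a coset $\gamma H_W(F)$, the trace condition cuts out an affine quadric. Strong approximation holds on this quadric as soon as one norm is positive at $\sigma$, and the dynamics of the lattice on the sphere at infinity allows us to arrange that sign. Passing to the limit, we find that almost all local groups preserve every conjugacy class of $D$. This is enough to force centrality. The argument is given in Section \ref{sec:three}.

\subsubsection{Higher dimensions}
The case $n=3$ shows that the lifts of $H_W(F_v)$ and $H_{W'}(F_w)$ commute when $v \ne w$ split $B$ and $\dim (W+W') = 4$. In Section \ref{sec:higher} we remove the last condition by induction on $\dim(W \cap W')$. This produces commuting normal lifts of the groups $G(F_v)$, and centrality again follows.

\section{A quotient of the arithmetic completion} \label{sec:quotient}

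In this section we record the results that we need on the congruence subgroup problem, and we reduce centrality to a statement about almost all places.

\subsection{Metaplectic and semi-local results}

The following theorem is due to Prasad and Rapinchuk \cite{pr96}; see \cite[\S 3.6, Theorem 3, and \S 5]{pr10} for these formulations. Their general statements assume the Margulis--Platonov conjecture, which is known for the groups below \cite[Chapter 9]{plr}.

\begin{theorem} \label{thm:pr}
Let $k$ be a number field. Let $\mathcal{G}$ be the norm one group of a quaternion algebra over $k$, or the spin group of a quadratic form over $k$ in at least five variables. Assume that $\mathcal{G}(k \otimes_\Q \R)$ is noncompact.
\begin{enumerate}
\item The group $C(\mathcal{G})/\ol{[C(\mathcal{G}),\wh{\mathcal{G}}]}$ is cyclic, and its order divides the number of roots of unity in $k$. It is trivial if $\mathcal{G}(k_v)$ is not topologically simply connected for some real place $v$.
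\item Let $\Sigma$ be a finite set of finite places containing all those where $\mathcal{G}$ is anisotropic, and let $K \subseteq \prod_{v \in \Sigma}\mathcal{G}(k_v)$ be a compact open subgroup. Then every finite index subgroup of $\mathcal{G}(k) \cap K$ contains $\mathcal{G}(k) \cap K'$ for some open subgroup $K' \subseteq K$.
\end{enumerate}
\end{theorem}

In part (2), $\mathcal{G}(k) \cap K$ denotes the preimage of $K$ in $\mathcal{G}(k)$; there is no condition outside $\Sigma$. The theorem applies to each $H_W$ with $k=F$. It applies to $G$ with $k=E$, since for $n=3$ the group $G$ is the restriction of scalars of the norm one group of $B \otimes_F E$. (See Section \ref{subsec:clifford}.)

\subsection{The group $\wt{G}$}

Let $R \subseteq C(G)$ be the closed normal subgroup of $\wh{G}$ generated by the $j_W(C(H_W))$ for $W \in \cF$. Setting $\wt{G} = \wh{G}/R$ and $D = C(G)/R$, we have
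\[1 \rightarrow D \rightarrow \wt{G} \stackrel{\pi}{\longrightarrow} G(\A_f) \rightarrow 1.\]
The group $\wt{G}$ is locally compact and totally disconnected, and contains $G(F)$ as a dense subgroup. The map $\pi$ is open. Since $D$ is compact, $\pi$ is also proper, and hence closed.

For $W \in \cF$, the map $j_W$ induces a continuous homomorphism
\[\iota_W: H_W(\A_f) \rightarrow \wt{G}.\]
It lifts the inclusion $H_W(\A_f) \subseteq G(\A_f)$ and restricts to the natural inclusion on $H_W(F)$. By density of rational points, $\iota_{\gamma W}(\gamma h \gamma^{-1}) = \gamma \iota_W(h)\gamma^{-1}$ for $\gamma \in G(F)$.

Let $T$ be the set of finite places where $B$ ramifies. For a finite set $\Sigma$ of finite places, write $\A_f^\Sigma$ for the finite adeles away from $\Sigma$, and set $N^\Sigma = \pi^{-1}(G(\A_f^\Sigma))$. If $v \notin T$, then $H_W(F_v) \cong \SL_2(F_v)$ for $W \in \cF$, and every simple factor of $G$ over $F_v$ is isotropic. The $F_v$-points of such a factor form a perfect group with no proper noncentral normal subgroup \cite[\S 7.2]{plr}.

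\begin{lemma} \label{lem:semilocal}
Let $\Sigma \supseteq T$ be finite, and let $O \subseteq \wt{G}$ be either an open subgroup or a closed normal subgroup. If $\pi(O) \supseteq G(\A_f^\Sigma)$, then $O \supseteq N^\Sigma$.
\end{lemma}

\begin{proof}
A closed normal subgroup is the intersection of its products with the compact open subgroups, so we may assume that $O$ is open. Choose a compact open $K \subseteq \prod_{v \in \Sigma}G(F_v)$ and let $P = \pi^{-1}(K \times G(\A_f^\Sigma))$. The group $\pi(O \cap P)$ is open and contains $G(\A_f^\Sigma)$, so it has finite index in $\pi(P)$. Also, $O \cap D$ has finite index in $D$. Hence $O \cap P$ has finite index in $P$.

By Theorem \ref{thm:pr}.(2), $O$ contains $G(F) \cap K'$ for some open $K' \subseteq K$. This group is dense in $\pi^{-1}(K' \times G(\A_f^\Sigma))$, and $O$ is closed.
\end{proof}

\subsection{A criterion for centrality}

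\begin{proposition} \label{prop:criterion}
If $N^T$ centralizes $D$, then $D$ is central in $\wt{G}$.
\end{proposition}

\begin{proof}
The closed commutator subgroup of $N^T$ is normal in $\wt{G}$. Its image under $\pi$ is closed and contains $G(F_v)$ for all $v \notin T$, so it is $G(\A_f^T)$. By Lemma \ref{lem:semilocal}, this commutator subgroup is all of $N^T$.

Let $g \in \wt{G}$ lie over $\prod_{v \in T}G(F_v)$. For $y \in N^T$ we have $[g,y] \in D$. Since $D$ is central in $N^T$, the map $y \mapsto [g,y]$ is a continuous homomorphism to an abelian group, and is therefore trivial. So $g$ centralizes $N^T$, which contains $D$. These elements $g$ and the group $N^T$ together generate $\wt{G}$.
\end{proof}

\section{Centrality in dimension three} \label{sec:three}

Throughout this section we assume that $\dim V = 4$. Our goal is Proposition \ref{prop:three}. We describe the Fuchsian subgroups in Section \ref{subsec:clifford}, prove two approximation lemmas in Section \ref{subsec:approx}, and apply them to $D$ in Section \ref{subsec:classes}.

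\subsection{The Clifford algebra} \label{subsec:clifford}

In the Clifford algebra of $V$ we have $x^2 = Q(x)$ for $x \in V$. Write $g \mapsto g^*$ for the anti-involution that fixes $V$. Let $\delta$ be the product of the vectors in an orthogonal basis. Then $\delta$ anticommutes with $V$, it satisfies $\delta^*=\delta$, and $\delta^2 \in F$ is negative at $\sigma$. The center of $\Cl^0(V)$ is the field $E = F(\delta)$.

Fix $W \in \cF$ and identify $\Cl^0(W)$ with $B$. Then
\[\Cl^0(V) = B \oplus \delta B = B \otimes_F E\]
is a quaternion algebra over $E$, and $*$ is its conjugation. We call $\beta$ \emph{pure} if $\beta^* = -\beta$.

The vectors are exactly the odd elements fixed by $*$, so $g \in \Cl^0(V)^\times$ acts on $V$ by $g \cdot x = gxg^*$. Writing $e = g^*g \in E$ and $\ol{e}$ for its conjugate over $F$, we have
\begin{equation} \label{eqn:similitude} (g \cdot x)(g \cdot y) = e\ol{e}\; g(xy)g^{-1} \qquad (x,y \in V).\end{equation}
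Thus $g$ acts as a similitude, and $\Cl^0(g \cdot W) = gBg^{-1}$. In particular, $g \cdot W \in \cF$. The group $G$ is defined by $g^*g=1$, and $H_W$ is the norm one group $B^1$ of $B$.

\begin{lemma} \label{lem:fuchsian}
Let $\beta \in \Cl^0(V)$ be pure with $\beta^2 \in F^\times$. Assume that $\beta^2$ is not a square at any place where $B$ ramifies. Then there are at least two subspaces $W' \in \cF$ with $\beta \in \Cl^0(W')$.
\end{lemma}

\begin{proof}
By the Hasse principle, there is a pure $\beta_0 \in B$ with $\beta_0^2=\beta^2$. Two pure elements of a quaternion algebra with the same nonzero square are conjugate, so $\beta = g\beta_0g^{-1}$ for some $g \in \Cl^0(V)^\times$. Then $W' = g \cdot W$ has the required property.

Choose $t \in F^\times$ so that $z = 1+t\delta\beta$ is invertible. As $z$ commutes with $\beta$, the space $z \cdot W'$ also has the required property. If $z \cdot W' = W'$, then $z$ normalizes $\Cl^0(W')$, so $z \in E^\times \Cl^0(W')^\times$ by the Skolem--Noether theorem. Since $z$ commutes with $\beta$, we could then write $z = (a_0+a_1\delta)(b_0+b_1\beta)$ with $a_i,b_i \in F$. But $1,\delta,\beta,\delta\beta$ are linearly independent over $F$, and the equations $a_0b_0=1$, $a_1b_1=t$, and $a_0b_1=0$ are inconsistent.
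\end{proof}

\subsection{Two approximation lemmas} \label{subsec:approx}

For $\gamma \in G(F)$, write $\gamma = \gamma_0+\delta\gamma_1$ with $\gamma_0,\gamma_1 \in B$, and set $\nu(\gamma) = \Nrd(\gamma_1)$. If $b \in B^1(F)$, the trace of $\gamma b$ lies in $F$ exactly when $\gamma_1b$ is pure. We are thus led to study the pure quaternions of norm $\nu(\gamma)$.

\begin{lemma} \label{lem:quadric}
Let $\nu \in F$ be totally positive, and let $c \in B \otimes_F \A_f$ be pure of norm $\nu$. Then $c$ is a limit of pure elements of $B$ of norm $\nu$.
\end{lemma}

\begin{proof}
The field $L = F(\sqrt{-\nu})$ is totally imaginary, and the existence of $c$ shows that it embeds in $B$ at each finite place. So there is a pure $c_0 \in B$ of norm $\nu$, and we identify $L$ with $F(c_0)$. At each finite place $u$, the elements $c_u$ and $c_0$ are conjugate. For almost all $u$, both lie in a maximal order $M_2(\mathcal{O}_u)$ and $2\nu$ is a unit, so they are conjugate under $\GL_2(\mathcal{O}_u)$. Hence $c = gc_0g^{-1}$ for some $g \in (B \otimes_F \A_f)^\times$.

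Let $\epsilon = \epsilon_\infty\epsilon_f$ be the quadratic idele class character of $L/F$. The reduced norms from $B^\times$ are the elements of $F^\times$ that are positive at the real places other than $\sigma$. Such an element that is negative at $\sigma$ has $\epsilon_\infty=-1$, because $L$ is complex at $\sigma$, and so it has $\epsilon_f=-1$. We may therefore choose $a \in B^\times$ with $\epsilon_f(\Nrd (a^{-1}g))=1$.

By class field theory, the idele with finite part $\Nrd(a^{-1}g)$ and infinite part $1$ equals $t\Nm(z)$ for some $t \in F^\times$ and some idele $z$ of $L$. The infinite components show that $t$ is totally positive, so $t = \Nrd(a')$ with $a' \in B^\times$. Thus $g = g_1aa'z_f$ with $g_1 \in B^1(\A_f)$. Since $z_f$ commutes with $c_0$,
\[c = g_1c_1g_1^{-1}, \qquad c_1 = (aa')c_0(aa')^{-1} \in B.\]
Finally, $B$ is split at $\sigma$, so $g_1$ is a limit of elements of $B^1(F)$ by strong approximation.
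\end{proof}

The next lemma shows that the positivity hypothesis can always be met.

\begin{lemma} \label{lem:sign}
Every nonempty open subset of $\wt{G}$ contains an element $\gamma \in G(F)$ with $\nu(\gamma)$ totally positive.
\end{lemma}

\begin{proof}
As $B$ is definite at the real places other than $\sigma$, it suffices to make $\nu(\gamma)$ positive at $\sigma$. We work at that place.

Let $x$ span $W^\perp$, so that $Q(x)>0$. The vector $x$ commutes with $B$ and anticommutes with $\delta$. Therefore
\[\gamma \cdot x = (\gamma_0+\delta\gamma_1)(\gamma_0^*-\delta\gamma_1^*)x = (\Nrd \gamma_0-\delta^2\Nrd\gamma_1)x + \delta(\gamma_1\gamma_0^*-\gamma_0\gamma_1^*)x,\]
and the last term lies in $W$. The equation $\gamma^*\gamma=1$ gives $\Nrd\gamma_0+\delta^2\Nrd\gamma_1=1$, whence
\[\langle x,\gamma \cdot x \rangle = (1-2\delta^2\nu(\gamma))Q(x).\]
Since $\delta^2<0$, we need to arrange that $\langle x,\gamma \cdot x \rangle > Q(x)$.

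The given open set contains a coset $\gamma'\Lambda$, with $\gamma' \in G(F)$ and $\Lambda$ arithmetic. Put $x' = \gamma'^{-1} \cdot x$. The group $\Lambda$ is a lattice in $\Spin(3,1)$, so the ordered pairs of fixed points of its loxodromic elements are dense in $\partial\mathbf{H}^3 \times \partial\mathbf{H}^3$. Fix one half of the light cone. Pairing with $x$, or with $x'$, takes both signs on it. We can thus find a loxodromic $\lambda \in \Lambda$ whose attracting and repelling eigenvectors $e_+,e_-$ in this half satisfy $\langle x',e_+ \rangle>0$ and $\langle x,e_- \rangle<0$. Note that $\langle e_+,e_- \rangle<0$. If $\rho>1$ is the eigenvalue on $e_+$, then as $i \rightarrow +\infty$,
\[\langle x, \gamma'\lambda^i \cdot x \rangle = \langle x',\lambda^i \cdot x \rangle = \rho^i\,\frac{\langle x,e_- \rangle\langle x',e_+ \rangle}{\langle e_+,e_- \rangle}+O(1) \rightarrow +\infty.\]
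Take $\gamma = \gamma'\lambda^i$ with $i$ large.
\end{proof}

\subsection{Conjugacy classes in $D$} \label{subsec:classes}

Fix a finite place $v \notin T$. Since $B_v \cong M_2(F_v)$, there is a pure $\xi_v \in B_v$ with $(\delta\xi_v)^2=1$. The group
\[S_v = \{s_0+s_1\delta\xi_v : s_0,s_1 \in F_v,\ s_0^2-s_1^2=1\} \subseteq G(F_v)\]
is a split torus. The following is the main step of the paper.

\begin{proposition} \label{prop:centralizer}
For all $d \in D$ and $s \in S_v$, some element of $\pi^{-1}(s)$ commutes with $d$.
\end{proposition}

\begin{proof}
Let $\mathcal{E} \subseteq \wt{G} \times G(\A_f)$ be the set of pairs $(g,t)$ such that $g$ commutes with an element of $\pi^{-1}(t)$. It is the image of the closed set of commuting pairs under the proper map $\mathrm{id} \times \pi$, so it is closed. It is therefore enough to fix a compact open subgroup $U \subseteq \wt{G}$ and to find $(h,s') \in \mathcal{E}$ with $h \in dU$ and with $s' \in G(F_v)$ arbitrarily close to $s$.

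{\bf Step 1} (local targets): Choose a compact open subgroup $K = \prod_u K_u$ of $B^1(\A_f)$ with $\iota_W(K) \subseteq U$. Let $\Sigma \supseteq T \cup \{v\}$ be a finite set such that for $u \notin \Sigma$ there is an isomorphism $B_u \cong M_2(F_u)$ taking $K_u$ to $\SL_2(\mathcal{O}_u)$.

For $u \in \Sigma \setminus \{v\}$, choose an invertible pure $\xi_u \in B_u$. If $u \in T$, we require that $(\delta\xi_u)^2$ not be a square in $F_u$. This is possible because every nonsquare is the square of a pure element of $B_u$, and $F_u$ has at least four square classes. For each $u \in \Sigma$, choose
\[k_u = a_u+t_u\delta\xi_u \in G(F_u), \qquad a_u \in F_u,\quad t_u \in F_u^\times,\]
so close to $1$ that the adele $k = (k_u)_{u \in \Sigma}$, with trivial components elsewhere, lies in $\pi(U)$.

{\bf Step 2} (a rational element): We have $k \in \pi(dU)$. By Lemma \ref{lem:sign}, there is $\gamma \in G(F) \cap dU$ such that $\nu(\gamma)$ is totally positive and $\gamma$ is as close as we wish to $k_u$ at each $u \in \Sigma$. In particular, $\gamma_1$ is invertible and is close to $t_u\xi_u$ at these places.

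{\bf Step 3} (correcting the trace): We claim that for each finite place $u$ there is $b_u \in K_u$ with $\Trd(\gamma_1b_u)=0$. Suppose first that $u \in \Sigma$. The function $b \mapsto \Trd(t_u\xi_ub)$ on $B^1(F_u)$ vanishes at $1$ and has nonzero derivative there. By the implicit function theorem, a solution $b_u$ exists once $\gamma$ is close enough to $k_u$, and it may be taken to tend to $1$ as $\gamma$ tends to $k_u$. If $u \notin \Sigma$, write $\gamma_1 = \kappa_1 \Delta \kappa_2$ with $\kappa_i \in \SL_2(\mathcal{O}_u)$ and $\Delta$ diagonal. Then $b_u = \kappa_2^{-1}\left(\begin{smallmatrix} 0 & 1 \\ -1 & 0\end{smallmatrix}\right)\kappa_1^{-1}$ is a solution.

The adele $c = (\gamma_1b_u)_u$ is pure of norm $\nu(\gamma)$. By Lemma \ref{lem:quadric}, it is approximated by a pure $c' \in B$ of the same norm. Then $b = \gamma_1^{-1}c'$ lies in $B^1(F)$ and approximates $(b_u)_u$, so we may assume that $b \in K$. Set $h = \gamma b$. Since $b = \iota_W(b) \in U$, we have $h \in dU$. Moreover, $h$ has trace in $F$, and it is as close as we wish to $k_u$ at each $u \in \Sigma$.

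{\bf Step 4} (the centralizer): Write $h = a+\beta$ with $a \in F$ and $\beta$ pure. Then $\beta^2 = a^2-1 \in F$, and $\beta$ is close to $t_u\delta\xi_u$ for $u \in \Sigma$. It follows that $\beta^2$ is nonzero, and is not a square at any place of $T$. At a real place other than $\sigma$ the group $G$ is compact, so $|a| \le 1$ and $\beta^2<0$. Lemma \ref{lem:fuchsian} now gives $W' \in \cF$ with $\beta \in \Cl^0(W')$, and hence $h \in H_{W'}(F)$.

At $v$, the element $\beta^2$ is close to $t_v^2$, so it has a square root $r \in F_v$ close to $t_v$. If $s = s_0+s_1\delta\xi_v$, then
\[s' = s_0+s_1r^{-1}\beta \in H_{W'}(F_v)\]
is close to $s$ and commutes with $h$ in $H_{W'}(\A_f)$. So the lift $\iota_{W'}(s')$ commutes with $\iota_{W'}(h)=h$. Thus $(h,s') \in \mathcal{E}$, as needed.
\end{proof}

\begin{proposition} \label{prop:three}
If $\dim V = 4$, then $D$ is central in $\wt{G}$.
\end{proposition}

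\begin{proof}
The elements of $\wt{G}$ that preserve every conjugacy class of $D$ form a closed normal subgroup $P$ containing $D$. By Proposition \ref{prop:centralizer}, $\pi(P)$ contains $S_v$ for all $v \notin T$. The torus $S_v$ has noncentral projection to each simple factor of $G(F_v) = \SL_2(E \otimes_F F_v)$, so $\pi(P)$ contains $G(F_v)$. As $\pi(P)$ is closed, we obtain $P \supseteq N^T$.

Let $D' \subseteq D$ be an open normal subgroup. It is a union of conjugacy classes, so it is normalized by $N^T$. Let $O$ be the group of elements of $\wt{G}$ that normalize $D'$ and act trivially on $D/D'$. To see that $O$ is open, embed $D$ in a compact open subgroup of $\wt{G}$, and choose an open normal subgroup $U$ of the latter with $U \cap D \subseteq D'$. Then $[U,D] \subseteq D'$, so $U \subseteq O$.

Since $D/D'$ is finite, $O \cap N^T$ is a closed subgroup of finite index in $N^T$. The groups $G(F_v)$ with $v \notin T$ have no proper subgroups of finite index, so $\pi(O) \supseteq G(\A_f^T)$. Lemma \ref{lem:semilocal} gives $O \supseteq N^T$. As $D'$ is arbitrary, $N^T$ centralizes $D$, and Proposition \ref{prop:criterion} applies.
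\end{proof}

\section{Centrality in higher dimensions} \label{sec:higher}

We now assume that $\dim V \ge 5$. We first prove that the lifts of the Fuchsian groups at different places commute, and then deduce that $D$ is central.

\subsection{Commuting lifts}

For $W \in \cF$ and a finite place $v \notin T$, write $H_{W,v} = \iota_W(H_W(F_v))$. This group is isomorphic to $\SL_2(F_v)$, so it is perfect.

Suppose that $V' \subseteq V$ has dimension $4$ and contains a member of $\cF$. Then $V'$ contains a vector that is negative at $\sigma$, so it is nondegenerate of signature $(3,1)$ there. Apply the construction of Section \ref{sec:quotient} to $G' = \Spin(V')$ and the same algebra $B$. By Proposition \ref{prop:three}, the result $\wt{G}'$ is a central extension of $G'(\A_f)$. There is a continuous homomorphism $\wt{G}' \rightarrow \wt{G}$ compatible with $\iota_W$ for all $W \in \cF$ contained in $V'$. For these $W$, we also write $H_{W,v}$ for the corresponding subgroup of $\wt{G}'$.

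\begin{lemma} \label{lem:generate}
Let $W_1,W_2,W_3 \in \cF$ be contained in $V'$, with $W_1 \ne W_2$, and let $w \notin T$ be a finite place. The closed subgroup $P \subseteq \wt{G}'$ generated by $H_{W_1,w}$ and $H_{W_2,w}$ contains $H_{W_3,w}$.
\end{lemma}

\begin{proof}
We may identify $G'(F_w)$ with $\SL_2(E')$, for a quadratic \'etale $F_w$-algebra $E'$, in such a way that $H_{W_1}(F_w) = \SL_2(F_w)$. The image $\ol{P}$ of $P$ in $G'(F_w)$ is closed, so it is a $p$-adic Lie group. Its Lie algebra contains the $F_w$-subalgebra generated by the Lie algebras of $H_{W_1}$ and $H_{W_2}$. These are distinct, being $\bigwedge^2 W_1$ and $\bigwedge^2 W_2$ over $F_w$. Since $\mathfrak{sl}_2(E')/\mathfrak{sl}_2(F_w)$ is an irreducible $\mathfrak{sl}_2(F_w)$-module, they generate $\mathfrak{sl}_2(E')$. Hence $\ol{P}$ is open.

The group $\ol{P}$ contains $\diag(\varpi,\varpi^{-1})$ for a uniformizer $\varpi$ of $F_w$. Conjugating a neighborhood of $1$ by powers of this element, we see that $\ol{P}$ contains all upper and lower unitriangular matrices. So $\ol{P} = G'(F_w)$. It follows that $H_{W_3,w}$ lies in the product of $P$ with the center of $\wt{G}'$. We conclude by taking commutator subgroups.
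\end{proof}

\begin{proposition} \label{prop:commute}
Let $W,W' \in \cF$, and let $v \ne w$ be finite places outside $T$. Then $H_{W,v}$ and $H_{W',w}$ commute in $\wt{G}$.
\end{proposition}

\begin{proof}
We use descending induction on the dimension of $I = W \cap W'$. If $W=W'$, the claim holds because $\iota_W$ is a homomorphism. If $\dim I = 2$, let $V' = W+W'$. In $\wt{G}'$, the commutator pairing between $H_{W,v}$ and $H_{W',w}$ takes central values, so it is bimultiplicative. It is trivial because $H_{W,v}$ is perfect.

Suppose that $\dim I \le 1$. Choose $e \in W \setminus W'$ so that $I+Fe$ is nondegenerate, and let $V' = W'+Fe$. We claim that there is a nondegenerate plane $L$ with $I+Fe \subseteq L \subseteq V'$ that is anisotropic at every place where $B$ ramifies. If $\dim I = 1$, take $L = I+Fe$; it lies in $W$, which is anisotropic at those places. If $I=0$, the orthogonal complement of $e$ in $V'$ is ternary, so it represents more than one square class at each finite place. By weak approximation, it contains $e'$ such that $-Q(e)Q(e')$ is nonzero and is not a square at any place of $T$. Take $L = Fe+Fe'$. The condition at the ramified real places is automatic, since $V$ is definite there.

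Let $\beta \in \Cl^0(V')$ be the product of the vectors in an orthogonal basis of $L$. Then $\beta$ is pure and $\beta^2 = -\det L$. Lemma \ref{lem:fuchsian}, applied to $V'$, gives distinct $W_1,W_2 \in \cF$ inside $V'$ with $\beta \in \Cl^0(W_i)$. This means that $\bigwedge^2L \subseteq \bigwedge^2W_i$, so $L \subseteq W_i$. In particular, $\dim(W \cap W_i) > \dim I$.

By induction, $H_{W_1,w}$ and $H_{W_2,w}$ centralize $H_{W,v}$. The preimage in $\wt{G}'$ of this centralizer is closed, so it contains $H_{W',w}$ by Lemma \ref{lem:generate}.
\end{proof}

\subsection{Centrality}

\begin{proposition} \label{prop:higher}
If $\dim V \ge 5$, then $D$ is central in $\wt{G}$.
\end{proposition}

\begin{proof}
For a finite place $v \notin T$, let $G_v \subseteq \wt{G}$ be the closed subgroup generated by the $H_{W,v}$ for $W \in \cF$. It is normalized by the dense subgroup $G(F)$, so it is normal. Its image $\pi(G_v)$ is a noncentral normal subgroup of $G(F_v)$, and hence equals $G(F_v)$. By Proposition \ref{prop:commute}, $G_v$ and $G_w$ commute for $v \ne w$.

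Fix $v \notin T$, and consider the closed normal subgroup generated by the $G_w$ with $w \notin T \cup \{v\}$. It surjects onto $G(\A_f^{T \cup \{v\}})$, so it contains $D$ by Lemma \ref{lem:semilocal}. Therefore $G_v$ centralizes $D$.

The centralizer of $D$ is thus a closed normal subgroup whose image contains $G(\A_f^T)$. By Lemma \ref{lem:semilocal} it contains $N^T$, and Proposition \ref{prop:criterion} completes the proof.
\end{proof}

\section{The Lefschetz property} \label{sec:lefschetz}

We now combine the preceding results to prove the statements of the introduction.

\subsection{Generation of the congruence kernel}

\begin{proof}[Proof of Main Theorem \ref{mthm:generation}]
Propositions \ref{prop:three} and \ref{prop:higher} show that $R \supseteq \ol{[C(G),\wh{G}]}$. Conversely, let $W \in \cF$. The group $H_W(F_\sigma) \cong \SL_2(\R)$ is not simply connected, so Theorem \ref{thm:pr}.(1) gives $C(H_W) = \ol{[C(H_W),\wh{H}_W]}$. Applying $j_W$, we find that $j_W(C(H_W)) \subseteq \ol{[C(G),\wh{G}]}$. Hence $R = \ol{[C(G),\wh{G}]}$ and $D = \mu_G$. The bound on the order is Theorem \ref{thm:pr}.(1) for $G$.
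\end{proof}

For an arithmetic subgroup $\Gamma$, let $\wh{\Gamma}$ be its closure in $\wh{G}$. This is a compact open subgroup isomorphic to the profinite completion of $\Gamma$, and $\wh{\Gamma} \cap G(F) = \Gamma$. We have $\wh{G} = \wh{\Gamma}\, G(F)$, and $\cF$ is stable under $G(F)$. It follows that
\begin{equation} \label{eqn:level} R \textrm{ is topologically generated by the $\wh{\Gamma}$-conjugates of the groups } j_W(C(H_W)),\ W \in \cF.\end{equation}

\begin{proof}[Proof of Corollary \ref{coro:criterion}]
Since $\Gamma_W$ is congruence, its closure in $\wh{H}_W$ contains $C(H_W)$. By (\ref{eqn:level}), $\wh{\Gamma} \supseteq R$. Put $\wt{\Gamma} = \wh{\Gamma}/R$. The congruence closure of $\Gamma$ is $G(F) \cap \wt{\Gamma}D$. As $D$ is central, $\wt{\Gamma}$ is normal in $\wt{\Gamma}D$, and the quotient is a quotient of $D=\mu_G$.
\end{proof}

\subsection{Cohomology and homology}

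\begin{proof}[Proof of Main Theorems \ref{mthm:lefschetz} and \ref{mthm:main}]
For $A$ finite, $H^1(\Gamma,A)$ is the group of continuous homomorphisms $\wh{\Gamma} \rightarrow A$. The intersection of the $\wh{\Gamma}$ over all congruence subgroups is $C(G)$, so
\[\wt{H}^1(G,A) = \Hom_{\mathrm{cont}}(C(G),A).\]
The same holds for $H_W$, and restriction is composition with $j_W$.

Let $\alpha$ be a class of level $\Gamma$. As a homomorphism on $C(G)$, it is invariant under conjugation by $\wh{\Gamma}$. By (\ref{eqn:level}), it restricts to zero for all $W \in \cF$ if and only if it vanishes on $R$. Since $C(G)/R = \mu_G$, this proves Main Theorem \ref{mthm:lefschetz}. Main Theorem \ref{mthm:main} is the case $A = \mathbf{F}_p$, as $m \in \{2,4,6\}$ is prime to $p$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{mthm:integral}]
Write $\Gamma = G(F) \cap K$. The group $H_1(\Gamma,\Z)$ is finitely generated, and $H_1(\Gamma,\Z) \otimes \wh{\Z}$ is the abelianization of the profinite group $\wh{\Gamma}$. From $\wh{\Gamma}/C(G) = K$ we obtain an exact sequence
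\[C(G) \rightarrow H_1(\Gamma,\Z) \otimes \wh{\Z} \rightarrow K/\ol{[K,K]} \rightarrow 0.\]
So the image of $C(G)$ is $H_1^{\mathrm{ess}}(\Gamma) \otimes \wh{\Z}$. In the same way, $C(H_W)$ surjects onto $H_1^{\mathrm{ess}}(\Gamma_W) \otimes \wh{\Z}$.

Let $M$ be the cokernel in the statement. By (\ref{eqn:level}), the surjection $C(G) \rightarrow M \otimes \wh{\Z}$ is trivial on $R$, so $M \otimes \wh{\Z}$ is a quotient of $\mu_G$. Since $M$ is finitely generated, it is itself cyclic of order dividing $m$.
\end{proof}

\end{document}
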